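# Airy, Pearcey and discrete Gaussian fluctuations at the boundary of the smooth phase of periodic Aztec diamonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations at every point of the rough–smooth boundary of Aztec diamonds with periodic Fock weights of any genus. This includes the biased 2×2 model of Borodin and Duits for all parameters. Height increments converge to counts of the Airy process at regular points and of the Pearcey process at cusps, plus independent noise. The noise is a coordinate of an explicit discrete Gaussian vector whose centre moves linearly on the Jacobian.

## 1. Previous results and what is new

Borodin and Duits [BD] expressed the correlation kernel of the biased 2×2 periodic Aztec diamond through a linear flow on an elliptic curve. When the flow is periodic, they proved local convergence in the interior of the smooth (gas) region. Berggren and Borodin [BB] removed the periodicity of the flow and treated generic $k\times\ell$ weights. The theory was extended to Fock's weights in [BdT] and to other domains in [BBG]. These local limit theorems stay away from the arctic curves.

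To my knowledge, the fluctuations on the rough–smooth boundary were known only for the unbiased two-periodic model.

* At the point where the boundary meets a diagonal, Chhita and Johansson [CJ] found an Airy correction to the gas kernel. Beffara, Chhita and Johansson [BCJ] showed that averaged height increments converge to the Airy point process.
* At the same point, Chhita, Dauvergne and Finn [CDF] proved that the height converges to the Airy counting function plus independent gas noise. In a remark after their height theorem, they predict that this noise is a discrete Gaussian.
* At a cusp, Duits and Kuijlaars [DK] found the double-integral part of the Pearcey kernel, without its Gaussian part, in a subleading term of the correlation kernel. They did not derive a Pearcey limit for a random observable.

This paper proves three new things.

1. The Airy limit holds at **every regular boundary point, for every bias, period and genus**.
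2. The **Pearcey process** is the limit at every cusp.
3. The noise has an **explicit discrete Gaussian law**. In genus one this confirms the prediction of [CDF].

The local limit theorem of [BD] is also extended to the boundary, with the optimal rate. We do not treat the convergence of lattice paths, which [CDF] also prove in their setting. At cusps we treat only height increments along lines transversal to the boundary.

## 2. Statement of results

### The weights

Let $\Sigma$ be a compact Riemann surface of genus $g\ge1$ with an antiholomorphic involution $\sigma$ whose fixed set consists of $g+1$ ovals $A_0,\dots,A_g$. They cut $\Sigma$ into halves $\Sigma^\pm$, each a disc with $g$ holes. Orient the ovals so that $\partial\Sigma^+=A_0-A_1-\dots-A_g$. For a path $P$ in $\Sigma^+$ from $A_0$ to $A_j$, put $\Lambda(P)=P-\sigma P$. This loop represents the cycle $B_j$.

Let $\omega=(\omega_1,\dots,\omega_g)$ be the $A$-normalised holomorphic differentials, $\Omega$ the period matrix, $\theta$ the theta function and $E(u,v)\sim v-u$ the prime form. The matrix $\Omega$ is purely imaginary, $\theta>0$ on $\mathbb R^g$, and the Abel map based on $A_0$ is real on $A_0$ [BCdT]. Inside $\theta$ we identify divisors with their Abel images. For $D=\sum n_aa$ put $E(D,u)=\prod E(a,u)^{n_a}$.

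Take four periodic sequences of *angles* $(\alpha_j),(\gamma_j),(\beta_j),(\delta_j)$, lying inside four disjoint arcs of $A_0$ in this cyclic order. Fix $t\in\mathbb R^g$.

White vertices are the points $(i,j-\frac12)$ and black vertices are the points $(i-\frac12,j)$, with $i,j\in\mathbb Z$. Edges join vertices differing by $(\pm\frac12,\pm\frac12)$. The other points of $(\frac12\mathbb Z)^2$ are faces. The Aztec diamond of size $n$ is the subgraph in $[0,n]^2$.

Define divisors $d(z)$ on $(\frac12\mathbb Z)^2$ by $d(0)=0$ and two rules:

* the half-steps from abscissa $i-1$ to $i$ add $\gamma_i$ and then $-\delta_i$;
* the half-steps from ordinate $j-1$ to $j$ add $-\alpha_j$ and then $\beta_j$.

Let $f$ and $f'$ be the faces to the right and left of an edge $w\to b$. Write $d(f)=d(w)+a$ and $d(f')=d(w)+a'$, and put
$$K(w,b)=\frac{E(a,a')}{\theta(t+d(f))\,\theta(t+d(f'))}.$$
This is Fock's Kasteleyn matrix [Fo, BCdT]. Let $K_n$ be its restriction to the diamond. In the dimer measure with weights $|K|$, distinct edges $w_ib_i$ are all present with probability $\prod K(w_i,b_i)\det K_n^{-1}(b_i,w_j)$ [Ke].

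Up to gauge, this class contains the periodic weights of [BB], with $\Sigma$ the spectral curve [Fo, BCdT]. It contains the biased 2×2 weights, with $g=1$ [BdT, §2.3]. It also contains quasi-periodic weights.

### The boundary of a smooth region

Let $\bar\alpha,\bar\beta,\bar\gamma,\bar\delta$ be the averages of the angles over a period, taken as divisors. Put
$$\ell_0=\log E(\bar\beta-\bar\delta,\cdot),\qquad \ell_1=\log E(\bar\delta-\bar\gamma,\cdot),\qquad \ell_2=\log E(\bar\alpha-\bar\beta,\cdot),$$
and $\ell=(\ell_1,\ell_2)$. Their periods are imaginary, so their real parts are single-valued. These real parts are $\sigma$-invariant.

The action at $(x,y)\in(0,1)^2$ is $F=\ell_0+x\ell_1+y\ell_2$. As in [BD, BB], the point $(x,y)$ lies on the boundary of the smooth region of $A_j$, $j\geq 1$, if $dF$ has a multiple zero $u_0\in A_j$. Fix such a point and relabel the ovals so that $j=1$.

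By Lemma 2, $d\ell_1$ and $d\ell_2$ do not both vanish at $u_0$. We assume $d\ell_2(u_0)\ne0$. Otherwise reflect in the diagonal. This gives a model of the same class with angles $(\gamma,\alpha,\delta,\beta)$ in place of $(\alpha,\gamma,\beta,\delta)$, action $-F$, and $-\ell_1$ in place of $\ell_2$. The results then hold with rows in place of columns.

In the coordinate $\zeta=\ell_2-\ell_2(u_0)$, which is real on $A_1$, write
$$\ell_1-\ell_1(u_0)=-\lambda\zeta+\kappa\zeta^2+O(\zeta^3),\qquad F-F(u_0)=\mu\zeta^r/r+O(\zeta^{r+1}),\quad\mu\ne0 .$$
Lemma 2 gives $\kappa\neq0$ and $r\in\{3,4\}$. Regular boundary points have $r=3$ and cusps have $r=4$. Put $\varepsilon=(n|\mu|)^{-1/r}$ and $\varsigma=\operatorname{sgn}\mu$. The scaled coordinates of $z=(z_1,z_2)$ are
$$T(z)=\varsigma\kappa\varepsilon^2(z_1-nx),\qquad Y(z)=-\varsigma\varepsilon\big(z_2-ny-\lambda(z_1-nx)\big).$$

Let $\mathbb P_{\rm gas}$ be the whole-plane measure attached to $A_1$ [BCdT], whose kernel is recalled in §3. For periodic weights it is a smooth Gibbs measure of [KOS]. With $f,f'$ as above, define the height function by
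$$h(f')-h(f)=\mathbf 1_{wb\text{ is a dimer}}-\mathbb P_{\rm gas}(wb).$$
Let $\eta_w$ indicate that $w$ is matched to the right, and put $\rho_w=\mathbb E_{\rm gas}\eta_w$. The faces $w^\pm=w\pm(0,\frac12)$ satisfy $h(w^+)-h(w^-)=\eta_w-\rho_w$. A *column* is a vertical line with integer abscissa.

### The limit objects

Let $\langle\vartheta\rangle$ be the contour from $\infty e^{-i\vartheta}$ through $0$ to $\infty e^{i\vartheta}$. Put $S_{T,Y}(Z)=Z^r/r+TZ^2-YZ$ and
$$\mathsf K_r(T,Y;T',Y')=\frac1{(2\pi i)^2}\int_{\mathcal C_r}\!dZ\int_{\mathcal C_r'}\!dW\,\frac{e^{S_{T,Y}(Z)-S_{T',Y'}(W)}}{Z-W}-\mathbf 1_{T>T'}\frac{e^{-\frac{(Y-Y')^2}{4(T-T')}}}{\sqrt{4\pi(T-T')}},$$
where
$$\mathcal C_3=\langle\tfrac\pi3\rangle,\quad \mathcal C_3'=\langle\tfrac{2\pi}3\rangle,\quad \mathcal C_4=\langle\tfrac\pi4\rangle-\langle\tfrac{3\pi}4\rangle,\quad \mathcal C_4'=\langle\tfrac\pi2\rangle.$$
Let $\mathcal P_r(T)$ be the determinantal process with this kernel. Then $\mathcal P_3(T)$ is the extended Airy point process at time $-T$, shifted by $-T^2$ [PS]. The process $-\mathcal P_4(T)$ is the Pearcey process of [TW] at time $-2T$.

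For a face $f$ put $e=t+d(f)\in\mathbb R^g$. Let $\mathbf m\in\mathbb Z^g$ be random with
$$\mathbb P(\mathbf m)\propto\exp\big(-\pi(\mathbf m-e)^{\mathsf T}(\operatorname{Im}\Omega)^{-1}(\mathbf m-e)\big),$$
and set $X_f=\mathbf m_1-\mathbb E\,\mathbf m_1$. The $X_f$ are taken independent of each other and of $\mathcal P_r$.

We write $\approx$ when the Lévy–Prokhorov distance between two laws tends to $0$. For periodic weights the law of $X_f$ depends only on $f$ modulo the periods. Once these classes are fixed, $\approx$ is ordinary convergence in law.

**Theorem A.** Choose $m$ columns whose $T$-coordinates converge to distinct numbers $T_1,\dots,T_m$ as $n\to\infty$.

**(a)** For any fixed number of edges in a window $|T|,|Y|\le C$, the probability that all are dimers differs from its gas value by $O(n^{-1/r})$.

**(b)** Let $s_1,\dots,s_m:\mathbb R\to\mathbb R$ be compactly supported, right-continuous, and Lipschitz apart from finitely many jumps. Put $s(w)=s_k(Y(w))$ on the $k$th column. Then
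$$N(s):=\sum_w s(w)(\eta_w-\rho_w)\ \approx\ -\operatorname{sgn}(\kappa)\sum_{k=1}^m\ \sum_{Y\in\mathcal P_r(T_k)}s_k(Y)+\sum_fJ_fX_f .$$
Here $f$ runs over the faces where the jumps occur, and $J_f=s(f-(0,\frac12))-s(f+(0,\frac12))$.

**(c)** Let $r=3$. Let $H$ be the average of $h$ over $\lfloor1/\varepsilon\rfloor$ consecutive faces of the first column with $Y=\log^2n+O(1)$. Take finitely many faces $f$ in the chosen columns whose scaled coordinates have distinct limits $(T_f,Y_f)$. Then, jointly in $f$,
$$h(f)-H\ \approx\ -\operatorname{sgn}(\kappa\mu)\,\#\big(\mathcal P_3(T_f)\cap(Y_f,\infty)\big)+X_f .$$

For Lipschitz test functions the noise in (b) is absent. For indicators, (b) says that $h(f)-h(f')$ is a signed Airy or Pearcey count plus $X_f-X_{f'}$. The proof also gives convergence of the mean in (b). Since $N(s)$ has $O(n^{1/r})$ terms, the rate in (a) is optimal.

**Theorem B.** Under $\mathbb P_{\rm gas}$, for $f\in\mathbb Z^2$, the variable $h(f)-\frac1L\sum_{j=1}^Lh(f-(0,j))$ converges in law to $X_f$ as $L\to\infty$.

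A quarter turn about a white vertex permutes the four families of angles and exchanges the two classes of faces. So Theorem B also holds at the other faces, with averages along rows.

Below, $c$ and $C$ are positive constants independent of $n$, $t$ and the vertices.

## 3. Exact formulas

The formulas of this section are due to [Fo, BCdT, BdT]. We derive them to fix signs and contours. For $\deg D=0$ put
$$\varphi_b(u)=\frac{\theta(t+d(b)-u)}{E(d(b),u)},\qquad \psi_w(v)=\theta(t+d(w)+v)E(d(w),v),$$
$$M_D(u,v)=\frac{\theta(t+D+v-u)}{\theta(t+D)E(u,v)}\,\frac{E(D,v)}{E(D,u)},\qquad M_f=M_{d(f)}.$$
These are multivalued half-differentials. All $\varphi_b$ and $M_D(\cdot,v)$ have the same multipliers, and all $\psi_w$ and $M_D(u,\cdot)$ have the inverse multipliers. Hence every integrand below is a single-valued form.

We use Fay's trisecant identity and two of its degenerations [Fay, Ch. II]. In this notation they read
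$$K(w,b)\varphi_b(u)\psi_w(v)=M_{f'}(u,v)-M_f(u,v),\tag{1}$$
$$\omega(u')\cdot\nabla_tM_f(u,v)=-M_f(u,u')M_f(u',v)+M_f(u,v)\,d_{u'}\log\frac{E(u,u')}{E(v,u')},\tag{2}$$
$$-M_f(u,v)M_f(v,u)=d_ud_v\log E(u,v)+\sum_{i,j}(\partial_i\partial_j\log\theta)(t+d(f))\,\omega_i(u)\omega_j(v).\tag{3}$$

Summing (1) around a vertex gives $K\varphi=0$ and $\psi K=0$. Let $K^+$ keep only the entries $K(w,b)$ with $b$ to the right of $w$, and put $p=K^+\varphi$. Then
$$p_w(u)\psi_w(v)=M_{w^+}(u,v)-M_{w^-}(u,v).\tag{4}$$
For $w=(i,j-\frac12)$, letting $v\to u$ gives
$$p_w\psi_w=d\log E(\beta_j-\alpha_j,\cdot)+\omega\cdot\big(\nabla\log\theta(t+d(w^+))-\nabla\log\theta(t+d(w^-))\big).\tag{5}$$

The definition of $d$ gives the following **pole rule**. The form $\varphi_b\psi_w$ has poles only at angles. It has none at the $\alpha$'s, $\beta$'s, $\gamma$'s or $\delta$'s when $b$ is respectively above, below, left of or right of $w$.

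Since $K\varphi=0$, we can compute $p_{w'}$ from either the left or the right neighbours of $w'$. So $p_{w'}\psi_w$ has no poles at $\gamma$'s or $\delta$'s when $w,w'$ lie in one column.

Write $\operatorname{Res}_\alpha$ for the sum of residues at the $\alpha$'s, and put
$$G_0(b,w)=-\mathbf 1_{b\text{ right of }w}\operatorname{Res}_\alpha\varphi_b\psi_w .$$
Let $D_n=\sum_{k=1}^n(\beta_k-\delta_k)$ and $\mathcal N(u,v)=M_{D_n}(v,u)$, so that $\mathcal N(u,v)\sim1/(u-v)$.

**Lemma 1.** On the whole lattice $KG_0=G_0K=1$. On the diamond,
$$K_n^{-1}=G_0-\mathcal I,\qquad \mathcal I(b,w)=\frac1{(2\pi i)^2}\oint_{u:\,\gamma}\oint_{v:\,\alpha}\varphi_b(u)\mathcal N(u,v)\psi_w(v),$$
where the contours are small positive circles around the indicated angles.

*Proof.* The entry $(KG_0)(w',w)$ vanishes unless $w,w'$ lie in one column. In that case it equals $-\operatorname{Res}_\alpha p_{w'}\psi_w$. If $w'$ is above $w$, there are no poles at the $\alpha$'s. If $w'$ is below $w$, there are no other poles, so the residues sum to zero. If $w'=w$, the entry is $1$ by (5).

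For $G_0K$ the same argument applies to $\varphi_b\,(\psi K^+)_{b'}$ with $b,b'$ on one vertical line. For $b=b'$ this form has $\operatorname{Res}_\alpha=-1$ by (1).

Since $K\mathcal I=0$, it remains to check that $G_0-\mathcal I$ vanishes at the black vertices just outside the diamond. If $b_1=-\frac12$, the integrand has no pole at the $\gamma$'s and both terms vanish. If $b_1=n+\frac12$, its only poles in $u$ are the $\gamma$'s and $v$. Hence $\mathcal I=-\operatorname{Res}_\alpha\varphi_b\psi_w=G_0$. ∎

The gas kernel of [BCdT] is
$$G(b,w)=G_0(b,w)+\frac1{2\pi i}\int_{\Lambda(P)}\varphi_b\psi_w,$$
where $P$ runs to $A_1$ from the gap between the $\alpha$ arc and the $\gamma$ arc. It satisfies $KG=GK=1$. The probabilities of $\mathbb P_{\rm gas}$ are given by Kenyon's formula with $G$ in place of $K_n^{-1}$. The existence of this measure also follows from Proposition 6, which is uniform in $t$, by recentring the diamond.

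The integral depends only on the starting point of $P$. Moving that point forward across an angle adds the residue there. Consequently
$$G(b,w)=\frac1{2\pi i}\int_{\Lambda(P)}\varphi_b\psi_w\tag{6}$$
whenever $P$ starts in one of the two arcs that the pole rule declares free of poles.

## 4. Contours

The zero count in the next lemma follows [DK, BB].

**Lemma 2.** For $z\in\mathbb R^2\setminus\{0\}$, all zeros of $z\cdot d\ell$ are simple and lie on ovals, and exactly two lie on $A_1$. In particular $\kappa\ne0$. Moreover $r\in\{3,4\}$, and $\Sigma^+=\{\kappa\operatorname{Im}\zeta>0\}$ near $u_0$.

*Proof.* Consider a real combination of the $d\ell_i$ with $k$ poles, whose residues change sign $\nu$ times around $A_0$. It has $2g-2+k$ zeros. Rolle's theorem gives $k-\nu$ zeros between consecutive poles of equal sign. It also gives two distinct zeros on each of $A_1,\dots,A_g$.

For $z\cdot d\ell$ we have $\nu=2$, so these are all the zeros. For $dF$ we have $\nu=4$, so a zero on $A_1$ has multiplicity at most three.

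It follows that $d\ell_1/d\ell_2$ is finite and non-real on $\Sigma^+$. It also follows that $\operatorname{Re}\ell_1$ increases, without critical points, along the arc from the last $\delta$ to the first $\gamma$. In a positively oriented real coordinate $u$ near $\alpha_1$, we thus have $d\ell_1/d\ell_2\sim c(u-\alpha_1)$ with $c>0$. So $\operatorname{Im}(d\ell_1/d\ell_2)>0$ on $\Sigma^+$. Near $u_0$ this ratio is $-\lambda+2\kappa\zeta+O(\zeta^2)$, which gives the last claim. ∎

**Normalisation.** Multiply $\varphi_b$ by $e^{-b\cdot\ell(u_0)}$ and $\psi_w$ by $e^{w\cdot\ell(u_0)}$, and conjugate $K$ and its inverses accordingly. This preserves the identities above and keeps $K$ bounded. We may therefore assume $\ell_i(u_0)=0$ for $i=0,1,2$.

The angles are periodic, and $\theta$ is periodic and positive on $\mathbb R^g$. Hence, on any fixed coordinate discs away from the angles, the functions
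$$\varphi_be^{-b\cdot\ell},\qquad \psi_we^{w\cdot\ell},\qquad E(v,u)\,\mathcal N(u,v)\,e^{-n\ell_0(u)+n\ell_0(v)}\tag{7}$$
are holomorphic and uniformly bounded. The last equals $1$ at $u=v$. Values at $u_0$ are taken in the coordinate $\zeta$.

**Lemma 3.** Let $\Theta$ be a nonconstant real combination of the $\ell_i$, and let $a\in\mathbb R$. Every component $O$ of $\{u\in\Sigma^+:\operatorname{Re}\Theta<a\}$ contains a half-disc around an angle where $\operatorname{Re}\Theta=-\infty$.

*Proof.* Otherwise $\operatorname{Re}\Theta$ attains its minimum over $\overline O$ at a regular point, with value less than $a$. By $\sigma$-invariance this is a local minimum on $\Sigma$ of a nonconstant harmonic function, which is impossible. ∎

The function $\operatorname{Re}F$ equals $-\infty$ at the $\alpha$'s and $\beta$'s, and $+\infty$ at the $\gamma$'s and $\delta$'s. Near $u_0$, the set $\Sigma^+\cap\{\operatorname{Re}F\ne0\}$ consists of $r+1$ sectors of alternating sign. Number them counterclockwise. The first and last are adjacent to $A_1$.

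**Lemma 4.** There are simple paths $P_\alpha,P_\gamma,P_\beta,P_\delta$ in $\Sigma^+$ from the four arcs to $u_0$, avoiding the angles, with these properties:

* They meet only at $u_0$.
* They arrive along rays in sectors $1,\dots,4$, in the counterclockwise cyclic order $\alpha,\gamma,\beta,\delta$.
* Away from $u_0$, we have $\operatorname{Re}F<0$ on $P_\alpha,P_\beta$ and $\operatorname{Re}F>0$ on $P_\gamma,P_\delta$.

With $\Lambda_a=\Lambda(P_a)$, we have $K_n^{-1}=G+R$, where
$$R(b,w)=-\frac1{(2\pi i)^2}\int_{u\in\Lambda_\beta-\Lambda_\alpha}\int_{v\in\Lambda_\gamma-\Lambda_\delta}\varphi_b(u)\mathcal N(u,v)\psi_w(v).\tag{8}$$

*Proof.* Fill the holes of $\Sigma^+$ to obtain a disc bounded by $A_0$. Let $O_k$ be the component of $\Sigma^+\cap\{\operatorname{Re}F\neq0\}$ containing sector $k$. By Lemma 3, applied to $\pm F$, each $O_k$ reaches $A_0$ at an angle of the corresponding sign.

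Suppose $O_1=O_3$. Then a Jordan curve in $O_1\cup\{u_0\}$ separates sector 2 from sector 4. It cuts one of $O_2,O_4$ off from $A_0$, a contradiction. Likewise $O_2\ne O_4$.

We thus obtain four paths, disjoint except at $u_0$, whose starting points alternate in sign around $A_0$. If two started in one arc, a path of the opposite sign would start in that arc too, which is impossible. So there is one in each arc, and planarity gives their order at $u_0$.

Let $U$ be the double of the part of $\Sigma^+$ between $P_\alpha$ and $P_\beta$ containing the $\gamma$ arc. Let $V$ be the double of the part between $P_\delta$ and $P_\gamma$ containing the $\alpha$ arc. Then $\partial U=\Lambda_\beta-\Lambda_\alpha$ and $\partial V=\Lambda_\gamma-\Lambda_\delta$. The part of $\partial V$ inside $U$ is $\Lambda_\gamma$.

Apart from $u=v$, the integrand of $\mathcal I$ has poles in $u$ only at $\gamma$'s and $\delta$'s, and in $v$ only at $\alpha$'s and $\beta$'s. Apply the residue theorem first to $v$ in $V$ and then to $u$ in $U$:
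$$\mathcal I=\frac1{(2\pi i)^2}\int_{\partial U}\int_{\partial V}\varphi_b\mathcal N\psi_w-\frac1{2\pi i}\int_{\Lambda_\gamma}\varphi_b\psi_w+\operatorname{Res}_{\gamma\cap V}\varphi_b\psi_w .$$
The singularity at $u=v=u_0$ is integrable because the rays are distinct. The last two terms sum to $G_0-G$, which proves (8). ∎

## 5. Asymptotics of the kernel

Put $I(z)=-\min_{A_1}\operatorname{Re}(z\cdot\ell)\ge0$ and $\tau=\operatorname{sgn}(\kappa)(1,\lambda)$. The function $I$ is continuous and positively homogeneous. It vanishes exactly when $u_0$ is a minimiser. By Lemma 2 this means $z\in\mathbb R_{\geq0}\tau$.

**Lemma 5.** We have $|G(b,w)|\le C|b-w|^{-1/2}e^{-I(b-w)}$.

*Proof.* Fix a unit vector $z^0$. By Lemma 2, the minimum of $\operatorname{Re}(z^0\cdot\ell)$ on $A_1$ is unique and nondegenerate. So this function decreases quadratically in the normal direction.

By Lemma 3 there is a path $P$, arriving normally at the minimiser, on which the function is elsewhere smaller than $-I(z^0)$. It starts near an angle where the function is $-\infty$. When $z=b-w$ has direction close to $z^0$, the arc of that angle is free of poles, so (6) applies.

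The minimiser $u_z$ depends analytically on the direction of $z$. Moving the end of $P$ with it gives
$$\operatorname{Re}(z\cdot\ell(u))\le-I(z)-c|z|\operatorname{dist}(u,u_z)^2\qquad\text{on }\Lambda(P).$$
Integrate using (7), and cover the unit circle by finitely many such sets of directions. ∎

In particular, $G$ is bounded and decays exponentially outside any cone around $\tau$. Since $I(z)+I(-z)\ge c|z|$, edge covariances in the gas decay exponentially.

Write $\mathsf K(z,z')=\mathsf K_r(T(z),Y(z);T(z'),Y(z'))$ if $\varsigma=1$. If $\varsigma=-1$, let $\mathsf K$ be the transposed kernel, which defines the same point process.

**Proposition 6.** Let $b,w$ lie in a window $|T|,|Y|\le C$. Uniformly in $b,w$,
$$R(b,w)=\operatorname{sgn}(\kappa)\,\varepsilon\,\varphi_b(u_0)\psi_w(u_0)\,\mathsf K^{\rm int}(b,w)+o(\varepsilon),$$
where $\mathsf K^{\rm int}$ is the double-integral part of $\mathsf K$. If $|T(b)-T(w)|\ge c$, the same formula holds for $G$ with $\mathsf K-\mathsf K^{\rm int}$ in place of $\mathsf K^{\rm int}$.

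For $r=3$, in the larger window $|T|\le C$, $-C\le Y\le\log^2n+C$, we have
$$|R(b,w)|\le C'\varepsilon e^{-Y(b)-Y(w)}.\tag{9}$$
In that window $|G(b,w)|\le C'\varepsilon e^{-|Y(b)-Y(w)|}$ if $\varsigma(T(b)-T(w))\ge c$, and $|G(b,w)|\le C'e^{-c'/\varepsilon^2}$ if $\varsigma(T(b)-T(w))\le-c$.

*Proof.* By (7), the exponent in (8) is $\Phi_b(u)-\Phi_w(v)$, where
$$\Phi_z=nF+(z-n(x,y))\cdot\ell=nF+O(\varepsilon^{-2}).$$
Note that $\varepsilon^{-2}=o(n)$. With $\zeta=\varepsilon Z$,
$$\Phi_z=\varsigma S_{T(z),Y(z)}(Z)+O(\varepsilon|Z|^3+\varepsilon|Z|^{r+1}).\tag{10}$$

Consider a loop whose path arrives in a sector adjacent to $A_1$. Push it off $u_0$ within that sector and its mirror image. It meets no loop of the other variable during this move, because $\operatorname{Re}F$ has the opposite sign there. It therefore contributes $O(e^{-cn})$.

The loops of sectors $2,\dots,r$ remain. Take their rays to bisect the sectors. The parts outside a small disc around $u_0$ contribute $O(e^{-cn})$. Inside the disc, the rescaled integrand is bounded by $Ce^{-c|Z|^r-c|W|^r}/|Z-W|$. So (7), (10) and dominated convergence apply.

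We now determine the signs. In (8), a pair of loops has total coefficient $+(2\pi i)^{-2}$ when the $v$-ray follows the $u$-ray counterclockwise, that is, for $(\alpha,\gamma)$ and $(\beta,\delta)$. Otherwise it has the opposite coefficient. All loops cross $A_1$ in the same direction. By Lemma 2 the rays lie in $\{\kappa\operatorname{Im}\zeta>0\}$. So the limit integral is
$$\operatorname{sgn}(\kappa)\sum_{\vartheta,\vartheta'}\frac{\operatorname{sgn}(\vartheta'-\vartheta)}{(2\pi i)^2}\int_{\langle\vartheta\rangle}dZ\int_{\langle\vartheta'\rangle}dW\,\frac{e^{\varsigma S_{T(b),Y(b)}(Z)-\varsigma S_{T(w),Y(w)}(W)}}{Z-W},$$
summed over $\vartheta,\vartheta'\in(0,\pi)$ with $\varsigma e^{ir\vartheta}=-1$ and $\varsigma e^{ir\vartheta'}=1$. For $\varsigma=1$ this is $\operatorname{sgn}(\kappa)\mathsf K^{\rm int}$. For $\varsigma=-1$, exchanging $Z$ and $W$ gives the same conclusion.

For (9), cut off the tips of the two remaining wedges so that $\operatorname{Re}\varsigma Z\ge1$ and $\operatorname{Re}\varsigma W\le-1$. The error in (10) does not depend on $Y$. The factors involving $Y$ are at most $Ce^{-Y(b)-Y(w)}e^{C|Z|+C|W|}$, which gives (9).

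Now consider $G$, and put $z=b-w$. If $\varsigma(T(b)-T(w))\le-c$, then $z$ has direction near $-\tau$ and length of order $\varepsilon^{-2}$, so Lemma 5 applies.

If $\varsigma(T(b)-T(w))\ge c$, use in (6) the loop constructed in Lemma 5 for the direction $\tau$. It passes through $u_0$ along the imaginary $\zeta$-axis from $\Sigma^+$ to $\Sigma^-$, hence downward exactly when $\kappa>0$. There
$$z\cdot\ell=\varsigma(T(b)-T(w))Z^2-\varsigma(Y(b)-Y(w))Z+O(\varepsilon|Z|^3).$$
The rest of the loop contributes $O(e^{-c/\varepsilon^2})$. The Gaussian integral gives the stated asymptotics, including the sign.

Finally, evaluating at $Z=\pm1$ gives $I(z)\ge|Y(b)-Y(w)|-C$. Lemma 5 then gives the remaining bound. ∎

Since $K$ and $G$ are bounded and $R=O(\varepsilon)$, Kenyon's formula proves **Theorem A(a)**.

## 6. The gas on a column

Under $\mathbb P_{\rm gas}$, the variables $\eta_w$ on a column form a determinantal process. Its kernel $\Pi$ is the restriction of $K^+G$ to that column. Since $\tau$ is not vertical, $|\Pi(w,w')|\le Ce^{-c|w-w'|}$. Put $\iota=\mathbf 1_{\kappa>0}$.

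**Lemma 7.** We have $\Pi^2=\Pi$ and $\Pi\,p(u_0)=\iota\,p(u_0)$. The sum of $p_w(u_0)\psi_w(u_0)$ over $L$ consecutive white vertices of the column is $-L+O(1)$.

*Proof.* Let $\phi$ be a bounded function on black vertices such that $K\phi$ vanishes off the column. Let $\phi_+$ and $\phi_-$ be its restrictions to the right and left of the column. Then $K\phi_\pm$ vanish off the column. On the column, $K\phi_+=K^+\phi$ and $K\phi_-=K\phi-K^+\phi$.

If $\kappa>0$, then $G(b,\cdot)$ decays exponentially on the right half-plane. Hence $G(K\phi_+)=(GK)\phi_+=\phi_+$, and so $\Pi K^+\phi=K^+\phi$. If $\kappa<0$, the same argument on the left gives $\Pi(K\phi-K^+\phi)=0$.

Taking $\phi=G(\cdot,w')$ and $\phi=\varphi(u_0)$ gives the first two claims. The last follows from (5), because $d\ell_2=d\zeta$. ∎

For a finitely supported function $s$ on the column, define $N(s)$ as in Theorem A and $J_f$ by the same formula at every face. Then $N(s)=\sum_fJ_fh(f)$.

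**Proposition 8.** Suppose $J_f$ is bounded at a fixed number of "jump faces" whose mutual distances tend to infinity. Suppose it is $O(\varepsilon)$ at $O(1/\varepsilon)$ other faces and zero elsewhere. Then for $k\ge2$, as $\varepsilon\to0$, the cumulants satisfy
$$\operatorname{Cum}^{\rm gas}_kN(s)=\sum_{\text{jump faces}}J_f^k\operatorname{Cum}_kX_f+o(1).$$

*Proof.* Order the column from bottom to top.

**Step 1: localisation.** Let $\mathsf c(w_1,\dots,w_k)$ be the joint cumulant of the $\eta_{w_i}$. It decays exponentially in the diameter of its arguments, because $\Pi$ decays exponentially. Since $\Pi^2=\Pi$,
$$\operatorname{Var}N(s)=\tfrac12\sum_{w,w'}(s(w)-s(w'))^2\,\Pi(w,w')\Pi(w',w).$$
This tends to $0$ along wider and wider tent functions $s\to1$. By Cauchy–Schwarz, so does the joint cumulant of $N(s)$ with any fixed $\eta$'s. Hence $\mathsf c$ sums to zero in each variable.

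Put $\mathsf g(w;f_2,\dots,f_k)=\sum_{w_j<f_j}\mathsf c(w,w_2,\dots,w_k)$. Any sum over $w_j<f_j$ may be replaced by minus the sum over $w_j>f_j$. So $\mathsf g$ decays exponentially in the diameter of its arguments.

Next, $\sum_w\mathsf g=0$. For $k=2$ this follows from the replacement just described and the symmetry of $\mathsf c$. For $k\ge3$, the zero-sum property shows that $\sum_w\mathsf g$ does not depend on $f_2$, and we let $f_2\to\infty$.

Therefore $\hat{\mathsf c}(f_1,\dots,f_k)=\sum_{w<f_1}\mathsf g(w;f_2,\dots,f_k)$ also decays exponentially in the diameter. Since $s(w)=\sum_{f>w}J_f$,
$$\operatorname{Cum}_kN(s)=\sum_{f_1,\dots,f_k}\hat{\mathsf c}(f_1,\dots,f_k)\prod_jJ_{f_j}=\sum_{\text{jump faces}}J_f^k\,\hat{\mathsf c}(f,\dots,f)+o(1).$$

Fix $f$. Let $\chi$ be the projection onto $\{w<f\}$, and put $\Pi_f=\chi\Pi\chi$. Tilt the gas by $\exp(\xi\sum_{w\in A}\eta_w)$ for a finite set $A$. The tilted density on $A$ is the diagonal of $e^\xi\Pi_A(1+(e^\xi-1)\Pi_A)^{-1}$, where $\Pi_A$ is the restriction to $A$. Differentiate $k-1$ times at $\xi=0$, let $A$ increase to $\{w<f\}$, and then sum over $w$. This gives
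$$\hat{\mathsf c}(f,\dots,f)=\operatorname{tr}Q_k(\Pi_f),\qquad Q_1(z)=z,\quad Q_{k+1}=z(1-z)Q_k'.\tag{11}$$

**Step 2: the variance.** Take the loops of Lemma 5 for the directions $(0,1)$ and $(0,-1)$. They start in the $\alpha$ arc and the $\beta$ arc. Add small signed circles around $\alpha$'s and $\beta$'s, respectively, so as to move their starting points homologically into the gaps next to the $\delta$ arc.

This gives cycles $\Gamma_-$ and $\Gamma_+$ of class $B_1$ with $\max_{\Gamma_-}\operatorname{Re}\ell_2<\min_{\Gamma_+}\operatorname{Re}\ell_2$. By (6), for all $w,w'$ in the column,
$$\Pi(w,w')=\frac1{2\pi i}\int_{\Gamma_\pm}p_w\psi_{w'}.$$
For $u\in\Gamma_-$ and $v\in\Gamma_+$, the terms at infinity vanish when (4) is telescoped, so
$$M_f(v,u)=\sum_{w<f}p_w(v)\psi_w(u),\qquad M_f(u,v)=-\sum_{w>f}p_w(u)\psi_w(v).\tag{12}$$

Let $\partial=\frac1{2\pi i}\sum_j\Omega_{1j}\,\partial/\partial t_j$, a real vector field. We use (12), (3) and the standard identity $\int_{v\in B_1}d_ud_v\log E=2\pi i\,\omega_1(u)$. They give
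$$\begin{aligned}\operatorname{tr}Q_2(\Pi_f)&=\sum_{w'<f<w}\Pi(w,w')\Pi(w',w)\\&=-\frac1{(2\pi i)^2}\int_{\Gamma_-}\int_{\Gamma_+}M_f(u,v)M_f(v,u)=\frac{\Omega_{11}}{2\pi i}+\partial^2\log\theta(t+d(f)).\end{aligned}\tag{13}$$

**Step 3: the flow $\partial$ raises the order of a cumulant.** Write $[w_1\cdots w_k]=\Pi(w_1,w_2)\cdots\Pi(w_k,w_1)$. We claim that, with cyclic indices,
$$\partial[w_1\cdots w_k]=\sum_{j}\sum_{w'}\big(\mathbf 1_{w'\ge w_j}-\mathbf 1_{w_{j+1}\ge w'}\big)\,[w_1\cdots w_j\,w'\,w_{j+1}\cdots w_k].\tag{14}$$
This is a Lax equation of Toda type. Compare the theta-function asymptotics of block Toeplitz determinants in [IJK].

To prove (14), write $[w_1\cdots w_k]$ as $(2\pi i)^{-k}$ times the integral of $\prod_j\psi_{w_j}(u_{j-1})p_{w_j}(u_j)$ over $\Gamma_-^k$. For $u,v\in\Gamma_-$ and $u'\in\Gamma_+$, equations (2), (4) and (12) give
$$\begin{aligned}\omega(u')\cdot\nabla_t\big(\psi_w(v)p_w(u)\big)={}&\sum_{w'\ge w}\psi_w(v)p_w(u')\psi_{w'}(u')p_{w'}(u)\\&-\sum_{w'\le w}\psi_{w'}(v)p_{w'}(u')\psi_w(u')p_w(u)\\&+\psi_w(v)p_w(u)\,d_{u'}\log\frac{E(u,u')}{E(v,u')}.\end{aligned}$$
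In the product rule, the logarithmic terms cancel around the cycle. Integrating $u'$ over $\Gamma_+$ and dividing by $2\pi i$ gives (14).

For $k\ge1$ put
$$a_k=\operatorname{tr}\Pi_f^k(1-\Pi_f)=\sum_{w_0>f}\ \sum_{w_1,\dots,w_k<f}[w_0w_1\cdots w_k].$$
Apply (14) to this sum. All series converge absolutely and uniformly in $t$. There are three kinds of insertion.

* Suppose $w'>f$ is inserted between two vertices below $f$. The weight is $1$. Since $\chi\Pi(1-\chi)\Pi\chi=\Pi_f(1-\Pi_f)$, each of the $k-1$ positions contributes $a_k-a_{k+1}$.
* Suppose $w'>f$ is inserted next to $w_0$. Each resulting cycle arises in two ways, with weights summing to $1$. Since $\chi\Pi(1-\chi)\Pi(1-\chi)\Pi\chi=\Pi_f(1-\Pi_f)^2$, the contribution is $a_k-a_{k+1}$.
* Suppose $w'<f$. For a resulting cycle $w_0w_1\cdots w_{k+1}$, the weights telescope to $\mathbf 1_{w_1\ge w_0}-\mathbf 1_{w_0\ge w_{k+1}}=-1$. The contribution is $-a_{k+1}$.

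Thus $\partial a_k=ka_k-(k+1)a_{k+1}$. This is exactly the action of $z(1-z)\frac d{dz}$ on the polynomials $z^k(1-z)$. So $\partial\operatorname{tr}Q_k(\Pi_f)=\operatorname{tr}Q_{k+1}(\Pi_f)$ for $k\ge2$. By (13),
$$\operatorname{tr}Q_k(\Pi_f)=\mathbf 1_{k=2}\frac{\Omega_{11}}{2\pi i}+\partial^k\log\theta(t+d(f)).$$

Finally, put $e=t+d(f)$ and let $\Omega_1$ be the first column of $\Omega$. Poisson summation gives
$$\mathbb E\,e^{\xi(\mathbf m_1-e_1)}=\exp\Big(\frac{\xi^2\Omega_{11}}{4\pi i}\Big)\frac{\theta\big(e+\xi\Omega_1/(2\pi i)\big)}{\theta(e)} .$$
Hence $\operatorname{tr}Q_k(\Pi_f)=\operatorname{Cum}_kX_f$, and (11) completes the proof. ∎

The law of $X_f$ is determined by its moments. Proposition 8 with one jump face and $\varepsilon=1/L$ therefore proves **Theorem B**.

## 7. Proof of Theorem A(b) and (c)

**Part (b).** Let $\mathcal S$ be the set of white vertices of the $m$ columns with $|Y|\le C$, where $C$ is large enough to cover the supports. Then $|\mathcal S|=O(1/\varepsilon)$.

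From now on $\Pi$ denotes the block-diagonal sum of the $m$ column kernels. Put $\Delta=K^+K_n^{-1}-\Pi$ on $\mathcal S$. Evaluating $p$ and $\psi$ at $u_0$, Proposition 6 gives, uniformly,
$$\Delta(w,w')=\operatorname{sgn}(\kappa)\,\varepsilon\,p_w\,\mathsf K(w,w')\,\psi_{w'}+o(\varepsilon).$$

Put $q=e^{\xi s}-1$ for complex $|\xi|\le\xi_0$. Choose $\xi_0$ so small that the matrix $|q||\Pi|$ of absolute values has norm at most $\frac12$ on both $\ell^1$ and $\ell^\infty$. Since $K_n+qK^+$ is the Kasteleyn matrix of the tilted weights,
$$\mathbb E\,e^{\xi\sum s(w)\eta_w}=\det(1+q\Pi+q\Delta)=\det(1+q\Pi)\det(1+\Delta'),\tag{15}$$
where $\Delta'=(1+q\Pi)^{-1}q\Delta$. The first factor is the moment generating function for $m$ independent gas columns.

For the second factor, put
$$\Delta''(w,w')=\operatorname{sgn}(\kappa)\,\varepsilon\,p_w\,\frac{q(w)}{1+\iota q(w)}\,\mathsf K(w,w')\,\psi_{w'}.$$
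As a function of $w$, this is $\varepsilon p_w$ times a bounded function whose increments are $O(\varepsilon)$ away from finitely many jumps. Since $\Pi p=\iota p$ and $\Pi$ decays exponentially,
$$\big|\big((1+q\Pi)\Delta''-q\Delta\big)(w,w')\big|\le\varepsilon\,\mathsf e(w),\qquad \mathsf e(w)=o(1)+Ce^{-c\operatorname{dist}(w,\text{jumps})}.$$
The Neumann series then gives $|(\Delta'-\Delta'')(w,w')|\le\varepsilon\,\mathsf e'(w)$, where $\mathsf e'=(1-|q||\Pi|)^{-1}\mathsf e$. The function $\mathsf e'$ is bounded, and $\varepsilon\sum_{\mathcal S}\mathsf e'\to0$.

It follows that the $k$th terms of the Fredholm expansions of $\det(1+\Delta')$ and $\det(1+\Delta'')$ differ by $o(1)$. By Hadamard's inequality both are bounded by $C^kk^{k/2}/k!$.

In the $k$th term for $\Delta''$, the factors $p$ and $\psi$ occur only as $\prod_ip_{w_i}\psi_{w_i}$. By Lemma 7, the bounded sequence $p_w\psi_w$ has mean $-1$ on long intervals. The remaining factor is piecewise continuous in the $Y(w_i)$, so the sums converge to integrals. For either sign of $\kappa$,
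$$-\operatorname{sgn}(\kappa)\frac{q}{1+\iota q}=e^{-\operatorname{sgn}(\kappa)\xi s}-1 .$$
Therefore, boundedly for $|\xi|\le\xi_0$,
$$\det(1+\Delta')\to\det\big(1+(e^{-\operatorname{sgn}(\kappa)\xi s}-1)\mathsf K_r\big)=\mathbb E\exp\Big(-\operatorname{sgn}(\kappa)\,\xi\sum_k\sum_{Y\in\mathcal P_r(T_k)}s_k(Y)\Big).\tag{16}$$

These functions are analytic in $\xi$, so their Taylor coefficients converge. By (15), (16) and Proposition 8, each cumulant of $N(s)$ differs by $o(1)$ from that of the right side of (b).

Every subsequence has a further subsequence along which the $J_f$ converge and the points $t+d(f)$ converge in $\mathbb R^g/\mathbb Z^g$. The limit law has exponential moments near $0$, so the method of moments proves (b).

**Part (c).** Put $L=\lfloor1/\varepsilon\rfloor$. Define $H_k$ like $H$, but in the $k$th column.

We first show that $H_k-H\to0$ in $L^2$. Write $H_k-H=\frac1L\sum_{j=1}^LD_j$, where $D_j$ is the height difference between the $j$th averaging faces of the two columns.

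In the gas, $D_j$ is centred. For $j\ge j'$, compute $D_j$ along a dual path that rises far up one column, crosses, and descends the other. Compute $D_{j'}$ along a similar path that goes far down. Exponential decay of edge covariances gives $|\operatorname{Cov}(D_j,D_{j'})|\le Ce^{-c|j-j'|}$. Hence $\mathbb E_{\rm gas}(H_k-H)^2=O(1/L)$.

Each $D_j$ can also be computed along a path of length $O(\varepsilon^{-2})$ on which $Y=\log^2n+O(1)$. By (9), the second moments in the diamond and in the gas differ by $O(\varepsilon^{-4}e^{-2\log^2n})$. This proves the claim.

We may therefore replace $H$ by the average in the column of $f$. Then $h(f)-H_k=N(s)$, where $s=\varsigma$ between $f$ and the averaging faces, and $s$ goes linearly to zero across those faces. By the Cramér–Wold device it suffices to treat linear combinations of such functions. Proposition 8 applies to them, and (15) holds with $\mathcal S$ extended up to $Y=\log^2n+C$. Only (16) needs a further argument.

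Conjugate all kernels by $e^{\nu_kY}$ on the $k$th column, with $\nu_k\in(0,\frac12)$ strictly decreasing as a function of $\varsigma T_k$. The kernel $\Pi$ keeps its exponential decay. The bounds in Proposition 6 become
$$|\Delta(w,w')|\le C\varepsilon e^{-cY(w)-cY(w')}.$$
For small $\xi_0$ it follows that $|\Delta'(w,w')|\le C\varepsilon e^{-cY(w')}$.

Truncating $\Delta$ to $Y(w),Y(w')\le C_1$ changes the entries of $\Delta'$ by at most $C\varepsilon e^{-cC_1/2}e^{-cY(w')/2}$. By Hadamard's inequality, the resulting change in $\det(1+\Delta')$ tends to $0$ as $C_1\to\infty$, uniformly in $n$.

The proof of (16) applies unchanged to the truncated kernel. Now let $C_1\to\infty$, using the finite exponential moments of Airy counts on half-lines. This gives (16), and the method of moments proves (c). ∎

## References

* [BB] T. Berggren, A. Borodin, *Geometry of the doubly periodic Aztec dimer model*, arXiv:2306.07482.
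* [BBG] T. Berggren, A. Borodin, T. George, *Dimer models on astroidal zig-zag graphs*, arXiv:2605.03896.
* [BCdT] C. Boutillier, D. Cimasoni, B. de Tilière, *Minimal bipartite dimers and higher genus Harnack curves*, Probab. Math. Phys. 4 (2023).
* [BCJ] V. Beffara, S. Chhita, K. Johansson, *Airy point process at the liquid-gas boundary*, arXiv:1606.08653.
* [BD] A. Borodin, M. Duits, *Biased 2×2 periodic Aztec diamond and an elliptic curve*, arXiv:2203.11885.
* [BdT] C. Boutillier, B. de Tilière, *Fock's dimer model on the Aztec diamond*, arXiv:2405.20284.
* [CDF] S. Chhita, D. Dauvergne, T. Finn, *The Airy line ensemble at the rough-smooth boundary*, arXiv:2602.24063.
* [CJ] S. Chhita, K. Johansson, *Domino statistics of the two-periodic Aztec diamond*, Adv. Math. 294 (2016).
* [DK] M. Duits, A. Kuijlaars, *The two periodic Aztec diamond and matrix valued orthogonal polynomials*, J. Eur. Math. Soc. 23 (2021).
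* [Fay] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352 (1973).
* [Fo] V. Fock, *Inverse spectral problem for GK integrable system*, arXiv:1503.00289.
* [IJK] A. Its, B.-Q. Jin, V. Korepin, *Entanglement in the XY spin chain*, J. Phys. A 38 (2005).
* [Ke] R. Kenyon, *Local statistics of lattice dimers*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997).
* [KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).
* [PS] M. Prähofer, H. Spohn, *Scale invariance of the PNG droplet and the Airy process*, J. Stat. Phys. 108 (2002).
* [TW] C. Tracy, H. Widom, *The Pearcey process*, Comm. Math. Phys. 263 (2006).
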